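\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\newcommand{\Or}{\mathrm{Or}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\tr}{\mathrm{tr}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\calfin}{\mathcal{FIN}}
\newcommand{\calvc}{\mathcal{VC}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\IK}{\mathbb{K}}
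\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\BFB}{\mathbf{B}}
\newcommand{\BFF}{\mathbf{F}}
\newcommand{\BFG}{\mathbf{G}}
\newcommand{\BFK}{\mathbf{K}}

\begin{document}

\title{On the classical assembly map for groups with torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the relative assembly map in algebraic $K$--theory from the
trivial family to the family of finite subgroups splits after
$K(n)$--localization, for all groups, all ring spectra and all $n\geq 1$.
For $n\geq 2$ Loday's assembly map itself then splits. The localization is
needed even over the integers: for a cyclic group of prime order $p\geq 5$,
Loday's map has a kernel in every sufficiently large even degree.
\end{abstract}

\subjclass[2020]{19D50, 19D55, 55P60}
\keywords{$K$--theory, group rings, assembly map, chromatic localization}

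\maketitle

\section{Introduction}

Let $\Gamma$ be a discrete group and $R$ a ring or ring spectrum, and write
$\IK$ for non-connective algebraic $K$--theory. The classical assembly map
\begin{equation}\label{classical}
B\Gamma_+\wedge\IK(R)\to\IK(R[\Gamma])
\end{equation}
goes back to Loday \cite{Lod76}. In the framework of Davis and L\"uck
\cite{DL98} it belongs to the trivial family of subgroups. It therefore
factors through the domains of the assembly maps for the families $\calfin$ of
finite and $\calvc$ of virtually cyclic subgroups. The first of the three
resulting maps is
\begin{equation}\label{relative}
B\Gamma_+\wedge\IK(R)\to\IH^{\Or\Gamma}(E\Gamma(\calfin);\BFK R).
\end{equation}
The second, from $\calfin$ to $\calvc$, is split injective for all groups and
rings by Bartels \cite{Bar03}. The third is an equivalence according to the
Farrell--Jones conjecture \cite{FJ93}. Neither statement concerns
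(\ref{relative}). So if $\Gamma$ has torsion, the injectivity of
(\ref{classical}) is a separate question, cf.~\cite[Question 1.1]{Mal17}.

Rationally, (\ref{relative}) is injective for every ring \cite{Lue02}, and
(\ref{classical}) is injective if $R=\IZ$ and the homology groups of $\Gamma$
are finitely generated \cite{BHM93}. Integrally, Ullmann and Wu \cite{UW17}
gave examples where injectivity fails and $R$ is a finite field. For finite
$\Gamma$, Malkiewich \cite[Corollary 1.3]{Mal17} proved what he calls a
$K(n)$--local Novikov conjecture: (\ref{classical}) splits after localization
at any Morava $K$--theory. His retraction uses that perfect
$R[\Gamma]$--modules are perfect over $R$, which fails for infinite groups.

Fix a prime $p$ and $n\geq 1$. Throughout, $L$ denotes Bousfield localization
at the Morava $K$--theory $K(n)$ or at a $v_n$--telescope $T(n)$.

\begin{theorem}\label{main}
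For every group $\Gamma$ and every ring spectrum $R$, the map (\ref{relative})
has a left inverse after applying $L$.
\end{theorem}

No finiteness is assumed, either for $E\Gamma(\calfin)$ or for the orders of
the finite subgroups. Twisted coefficients and invariants other than
$K$--theory are covered as well, see \ref{general}. We deduce the
$K(n)$--local Novikov conjecture for infinite groups in the following form.

\begin{theorem}\label{absolute}
Let $\Gamma$ be any group. In each of the following cases (\ref{classical})
has a left inverse after applying $L$.
\begin{enumerate}[\rm(1)]
\item $n\geq 2$, and $R$ is any ring spectrum.
\item $n=1$, and $R$ is a field algebraic over $\IQ_p$. This includes
      $R=\IC$, which is isomorphic to $\overline{\IQ}_p$.
\item $n=1$, $R$ is a ring, and the Farrell--Jones conjecture holds for
      $K_*(R[\Gamma])$.
\end{enumerate}
\end{theorem}

At height one this falls short of the full statement: we do not prove the
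splitting of (\ref{classical}) for arbitrary $\Gamma$ and $R$. By
Theorem~\ref{main}, all that is missing there is a splitting of the assembly
map for $\calfin$.

One may hope that for $R=\IZ$ the localization is unnecessary, at least for
injectivity on homotopy groups. This is false.

\begin{theorem}\label{counter}
Let $\Gamma$ be cyclic of prime order $p\geq 5$. For all sufficiently large
$i$, the kernel of the classical assembly map
\[
H_{2i}(B\Gamma;\IK(\IZ))\to K_{2i}(\IZ[\Gamma])
\]
contains an element of order $p$.
\end{theorem}

We know of no earlier counterexample with integer coefficients. Our proof
gives no explicit bound for $i$.

The method for Theorem~\ref{main} is that of \cite{Bar03}, which builds on
\cite{CP95}. One maps the coefficients, naturally in the orbit, to a third
functor made of homotopy fixed points, and shows that for this functor the
relative assembly map is an equivalence. Bartels verifies the last point by
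controlled algebra. We use the vanishing of Tate spectra, as Malkiewich does
for a single finite group. The passage to Theorem~\ref{absolute} uses known
results on the cyclotomic trace. The proof of Theorem~\ref{counter} adapts
Soul\'e's construction of $K$--theory classes from norm compatible units and
Bott elements \cite{Sou81}. A version of that construction for cyclic group
rings appears in \cite{BHM93}.

\section{Equivariant homology theories}\label{sec:orbit}

We use the language of $\infty$--categories. Let $\Sp_L$ be the category of
$L$--local spectra. Limits in $\Sp_L$ are formed in spectra, and
$L\colon\Sp\to\Sp_L$ preserves colimits. Let $\Cat$ be the category of small
idempotent complete stable categories and exact functors. Both $\Sp_L$ and
$\Cat$ have all small limits and colimits, and both are semiadditive.

A $\Gamma$--object in a category $\cald$ is a functor $X\colon
B\Gamma\to\cald$. For a $\Gamma$--set $S$ we write $S\otimes X$ for the
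coproduct of copies of $X$ indexed by $S$, with the diagonal action.

Let $\Or\Gamma$ be the category of transitive $\Gamma$--sets. For a family
$\calf$ of subgroups, $\Or_\calf\Gamma$ is the full subcategory of orbits with
isotropy in $\calf$. For a functor $\BFF\colon\Or\Gamma\to\Sp$ we have
\[
\IH^{\Or\Gamma}(E\Gamma(\calf);\BFF)\simeq\colim_{\Or_\calf\Gamma}\BFF,
\]
and the assembly maps are induced by inclusions of index categories
\cite{DL98}. We denote the groupoid of free orbits by $\Or_1\Gamma$, and its
inclusion by $j\colon\Or_1\Gamma\to\Or_\calfin\Gamma$. For a free orbit $T$
the space $T_{h\Gamma}$ is contractible and maps to $B\Gamma$. We use this to
identify $\Or_1\Gamma$ with $B\Gamma$.

Call a functor $\BFF$ on $\Or_\calfin\Gamma$ \emph{induced} if it is the left
Kan extension of $j^*\BFF$. For a finite subgroup $H$, the functor
$T\mapsto\Gamma\times_HT$ identifies $\Or_1H$ with the category of free
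$\Gamma$--orbits over $\Gamma/H$. Hence $\BFF$ is induced if and only if
\begin{equation}\label{induced}
\colim_{T\in\Or_1H}\BFF(\Gamma\times_HT)\to\BFF(\Gamma/H)
\end{equation}
is an equivalence for all finite $H$.

For a $\Gamma$--object $\calc$ in $\Cat$ and a $\Gamma$--set $S$ put
\[
\calc[S]=(S\otimes\calc)_{h\Gamma}\simeq\colim_{S_{h\Gamma}}\calc .
\]
If $\calc=\Perf(R)$ has the trivial action, then
$\calc[\Gamma/H]\simeq\Perf(R[H])$. Applying $\IK$ gives the functor $\BFK R$
of the introduction, and its assembly map for the trivial family is
(\ref{classical}); see \cite{BCKW} and \cite{HP04}.

\begin{lemma}\label{crossed}
The functor $\calc[-]\colon\Or_\calfin\Gamma\to\Cat$ is induced, and
$j^*\calc[-]\simeq\calc$.
\end{lemma}

\begin{proof}
The formula for $\calc[S]$ defines a colimit preserving functor on
$\Gamma$--objects in spaces. In that category $\Gamma/H$ is the colimit of the
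$\Gamma\times_HT$ over $T\in\Or_1H$. This gives the first claim. For a free
orbit $T$, the colimit of $\calc$ over the contractible space $T_{h\Gamma}$ is
its value at the corresponding point of $B\Gamma$.
\end{proof}

The following is the form of \cite[Proposition 2.4]{Bar03} that we shall use.

\begin{proposition}\label{splitcrit}
Let $\BFF\to\BFG$ be a map of functors $\Or_\calfin\Gamma\to\Sp_L$. Suppose
that it is an equivalence at $\Gamma/1$ and that $\BFG$ is induced. Then
\[
\colim_{\Or_1\Gamma}\BFF\to\colim_{\Or_\calfin\Gamma}\BFF
\]
has a left inverse in $\Sp_L$.
\end{proposition}

\begin{proof}
In the commutative square
\[
\xymatrix{
\colim_{\Or_1\Gamma}\BFF\ar[r]\ar[d]&\colim_{\Or_\calfin\Gamma}\BFF\ar[d]\\
\colim_{\Or_1\Gamma}\BFG\ar[r]&\colim_{\Or_\calfin\Gamma}\BFG
}
\]
the left map is an equivalence by the first hypothesis. The lower map is an
equivalence because left Kan extension does not change the colimit.
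\end{proof}

\section{Homotopy fixed points}\label{sec:fixed}

The functor $\BFG$ to which we apply \ref{splitcrit} will have a value of the
form $X^{hH}$ at $\Gamma/H$. Homotopy fixed points are contravariant in the
orbit, whereas we need a covariant functor. The covariance comes from summing
over the fibers of maps between orbits with finite isotropy.

\begin{proposition}\label{borel}
Let $\cald$ be a semiadditive category with small limits. To every
$\Gamma$--object $X$ in $\cald$ one can assign a functor
$\BFB(X)\colon\Or_\calfin\Gamma\to\cald$ with the following properties.
\begin{enumerate}[\rm(1)]
\item There is an equivalence $j^*\BFB(X)\simeq X$.
\item Let $\Phi\colon\cald\to\cald'$ be a functor between two such categories
      that preserves finite coproducts. Then there is a natural
      transformation $\Phi\circ\BFB(X)\to\BFB(\Phi X)$ which is an
      equivalence at $\Gamma/1$.
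\item If $\cald=\Sp_L$, then $\BFB(X)$ is induced.
\end{enumerate}
\end{proposition}

Note that $\Phi$ need not preserve infinite products. The proof uses a
locally finite version of $S\otimes X$ and three lemmata.

Since $\cald$ is pointed, $(F_+,X)\mapsto F\otimes X$ is a functor of the
finite pointed set $F_+$ and of $X\in\cald$. By right Kan extension we extend
it to pro-objects in finite pointed sets. A pro-object is then sent to the
limit of the values on its terms.

For a set $S$, let $S^+$ be the pro-object formed by the $F_+$ with
$F\subset S$ finite. For $F\subset F'$ the structure map $F'_+\to F_+$ sends
$F'\setminus F$ to the base point. A map $f\colon S\to S'$ with finite fibers
induces $S^+\to S'^+$ through the maps $f^{-1}(F)_+\to F_+$. We write
\[
S\boxtimes X=\lim_{F\subset S}F\otimes X
\]
for the value of the extended functor at $(S^+,X)$. It is functorial in $X$
and in maps of sets with finite fibers. On finite sets it agrees naturally
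with $S\otimes X$.

\begin{lemma}\label{product}
The collapse maps $S^+\to\{s\}_+$ give an equivalence
$S\boxtimes X\simeq\prod_SX$, natural in $X$ and in bijections of $S$. For
$\Phi$ as in \ref{borel} (2) there is a map
$\Phi(S\boxtimes X)\to S\boxtimes\Phi X$. It is natural in $X$ and in the
pro-object $S^+$, and it is the canonical equivalence if $S$ is finite.
\end{lemma}

\begin{proof}
By semiadditivity $F\otimes X\simeq\prod_FX$, and the structure maps become
the projections. Passing to the limit gives the first claim. The second
follows from the natural equivalence $\Phi(F\otimes X)\simeq F\otimes\Phi X$
and the universal property of the right Kan extension.
\end{proof}

If $S$ is a $\Gamma$--set and $X$ a $\Gamma$--object, then $S\boxtimes X$ is a
$\Gamma$--object by functoriality. The next lemma is the analogue of
\cite[Lemma 3.2]{Bar03}.

\begin{lemma}\label{coind}
Let $H\subset\Gamma$ be a finite subgroup and $T$ a finite $H$--set. The
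collapse map $(\Gamma\times_HT)^+\to T_+$ induces an equivalence
\[
\big((\Gamma\times_HT)\boxtimes X\big)^{h\Gamma}\simeq(T\otimes X)^{hH}
\]
that is natural in $T$.
\end{lemma}

\begin{proof}
The collapse map is $H$--equivariant. It is natural, because for a map
$T\to T'$ the preimage of $T'\subset\Gamma\times_HT'$ is $T$. By adjunction it
gives a $\Gamma$--map from $(\Gamma\times_HT)\boxtimes X$ to the
$\Gamma$--object coinduced from the $H$--object $T\otimes X$. By
\ref{product} the underlying map is the equivalence
$\prod_{\Gamma\times_HT}X\simeq\prod_{\Gamma/H}\prod_TX$. Now take homotopy
fixed points.
\end{proof}

The third lemma is the only place in the proof of Theorem~\ref{main} where
the nature of $L$ matters.

\begin{lemma}\label{tate}
For a finite group $H$, the functor $X\mapsto X^{hH}$ from $H$--objects in
$\Sp_L$ to $\Sp_L$ preserves all colimits.
\end{lemma}

\begin{proof}
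The norm map $L(X_{hH})\to X^{hH}$ is a natural equivalence. This is due to
Greenlees--Sadofsky \cite{GS96} and Hovey--Sadofsky \cite{HS96} for $K(n)$,
and to Kuhn \cite{Kuh04} for $T(n)$. Its source preserves colimits.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{borel}]
All maps in $\Or_\calfin\Gamma$ have finite fibers, so we may define
\[
\BFB(X)(S)=(S\boxtimes X)^{h\Gamma}.
\]

(1) Maps of free orbits are bijections. Thus \ref{product} gives
$\BFB(X)(T)\simeq\lim_{T_{h\Gamma}}X$, naturally in $T\in\Or_1\Gamma$. As
$T_{h\Gamma}$ is contractible, this is the value of $X$ at the corresponding
point of $B\Gamma$.

(2) We take the composite
\[
\Phi\big((S\boxtimes X)^{h\Gamma}\big)\to\big(\Phi(S\boxtimes X)\big)^{h\Gamma}
\to(S\boxtimes\Phi X)^{h\Gamma}
\]
of the canonical map and the map from \ref{product}. For $S=\Gamma/1$, Lemma
\ref{coind} with $H=1$ identifies both ends with $\Phi X$ by means of the
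collapse map $\Gamma^+\to\{1\}_+$. The map from \ref{product} is natural for
this collapse map, so the composite becomes the identity.

(3) By \ref{coind}, the map (\ref{induced}) for $\BFB(X)$ is
\[
\colim_{T\in\Or_1H}(T\otimes X)^{hH}\to X^{hH}.
\]
The map $\colim_{T\in\Or_1H}T\otimes X\to X$ of $H$--objects is an
equivalence, since $\colim_{T\in\Or_1H}T\simeq EH$ is contractible. The claim
therefore follows from \ref{tate}.
\end{proof}

\section{The coefficient spectra}\label{sec:coefficient}

We now prove Theorems~\ref{main} and \ref{absolute}. The first is the case
$E=\IK$, $\calc=\Perf(R)$ of the following result.

\begin{theorem}\label{general}
Let $E\colon\Cat\to\Sp$ be a functor that preserves finite products, and let
$\calc$ be a $\Gamma$--object in $\Cat$. Then the relative assembly map
\[
E(\calc)_{h\Gamma}\to\colim_{S\in\Or_\calfin\Gamma}E(\calc[S])
\]
has a left inverse after applying $L$.
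\end{theorem}

\begin{proof}
By \ref{crossed} and \ref{borel} (1), the functors $\calc[-]$ and
$\BFB(\calc)$ have equivalent restrictions to $\Or_1\Gamma$. Since $\calc[-]$
is induced, this equivalence extends to a natural transformation
$\calc[-]\to\BFB(\calc)$ on $\Or_\calfin\Gamma$. The functor
$LE\colon\Cat\to\Sp_L$ preserves finite coproducts. So \ref{borel} (2)
provides the second map in
\[
LE(\calc[-])\to LE\circ\BFB(\calc)\to\BFB(LE(\calc)).
\]
Both maps are equivalences at $\Gamma/1$, and the last functor is induced by
\ref{borel} (3). Apply \ref{splitcrit} to the composite.
\end{proof}

For Theorem~\ref{absolute} we use \ref{general} with topological cyclic
homology in the place of $E$. We need the following known results.
\begin{enumerate}[\rm(a)]
\item The functor $\TC/p$ preserves all colimits of connective cyclotomic
      spectra \cite[Section 2]{CMM21}.
\item For $n\geq 2$ and every ring spectrum $A$, the maps
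      $\IK(A)\leftarrow\IK(\tau_{\geq0}A)\to\TC(\tau_{\geq0}A)$ are
      $T(n)$--equivalences, and hence $K(n)$--equivalences
      \cite[Purity theorem and Section 4]{LMMT24}.
\item For every ring $A$, the map $\IK(A)\to\IK(A[1/p])$ is a
      $K(1)$--equivalence \cite[Theorem 1.1]{BCM20}. Recall that $K(1)$ and
      $T(1)$ define the same localization \cite{Mil81}, \cite{Bou79}.
\item For the ring of integers $\mathcal O$ of a finite extension of $\IQ_p$,
      the cyclotomic trace $\IK(\mathcal O)\to\TC(\mathcal O)$ is an
      isomorphism on mod $p$ homotopy groups in positive degrees
      \cite[Theorem C]{HM97}.
\end{enumerate}
In the next proof, the step from $\calfin$ to all subgroups is not new;
compare \cite{LRRV17}, \cite{CMM21} and \cite{LMMT24}.

\begin{lemma}\label{TC}
For a connective ring spectrum $R$, the assembly map
$B\Gamma_+\wedge\TC(R)\to\TC(R[\Gamma])$ has a left inverse after applying
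$L$.
\end{lemma}

\begin{proof}
By \ref{general} it suffices to split the assembly map for $\calfin$. There
is an equivalence of cyclotomic spectra
\[
\THH(R[\Gamma])\simeq\THH(R)\wedge\Sigma^\infty_+\Lambda B\Gamma,
\]
where $\Lambda B\Gamma$ is the free loop space. The cyclotomic structure of
the second factor comes from rotating and iterating loops
\cite[Section IV.3]{NS18}. Let $\Lambda_f$ be the union of the components that
belong to elements of finite order. Rotation and iteration preserve both
$\Lambda_f$ and its complement. Hence the projection $q$ in
\[
\colim_{\Gamma/H\in\Or_\calfin\Gamma}\THH(R[H])\xrightarrow{\ a\ }\THH(R[\Gamma])
\xrightarrow{\ q\ }\THH(R)\wedge\Sigma^\infty_+\Lambda_f
\]
is a map of cyclotomic spectra. So is the assembly map $a$, as colimits of
cyclotomic spectra are formed on underlying spectra. The composite $qa$ is an
equivalence of spectra \cite[Theorem 6.1]{LRRV17}, and therefore of cyclotomic
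spectra. Thus $\TC(a)$ has a left inverse. By (a), the canonical map from
$\colim\TC(R[H])$ to the source of $\TC(a)$ is an equivalence mod $p$. Since
$n\geq 1$, it is an $L$--equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{absolute}]
The cyclotomic trace is a natural transformation of functors on $\Cat$
\cite{BGT13}, so we have a commutative square
\[
\xymatrix{
B\Gamma_+\wedge\IK(R)\ar[r]\ar[d]&\IK(R[\Gamma])\ar[d]\\
B\Gamma_+\wedge\TC(R)\ar[r]&\TC(R[\Gamma]).
}
\]
By \ref{TC}, the theorem holds for every connective $R$ for which
$\IK(R)\to\TC(R)$ is an $L$--equivalence.

(1) Apply (b) to $R$ and to $R[\Gamma]$. It shows that we may replace $R$ by
$\tau_{\geq0}R$, and that the trace is then an $L$--equivalence.

(2) Let $\mathcal O$ be the integral closure of $\IZ_p$ in $R$, so that
$R=\mathcal O[1/p]$. By (c) we may replace $R$ by $\mathcal O$. This ring is a
filtered union of rings as in (d), and $\IK/p$ and $\TC/p$ commute with such
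unions, the latter by (a). So the fiber of
$\IK(\mathcal O)/p\to\TC(\mathcal O)/p$ is bounded above. It is therefore
$L$--acyclic, and the trace is an $L$--equivalence.

(3) Combine Theorem~\ref{main} with \cite[Theorem 1.3]{Bar03}.
\end{proof}

\section{Cyclic groups}\label{sec:cyclic}

It remains to prove Theorem~\ref{counter}. Let $p\geq 5$. For $m\geq 1$ let
$\Gamma_m\subset S^1$ be the subgroup of order $p^m$, and choose generators
$h_m$ with $h_{m+1}^p=h_m$. Put $\Gamma=\Gamma_1$ and $g=h_1$.

The spectrum $P_m=\Sigma^\infty_+B\Gamma_m$ is a commutative ring spectrum.
Regarding group elements as automorphisms of the free module of rank one gives
ring maps $\iota_m\colon P_m\to\IK(\IZ[\Gamma_m])$, compatible as $m$ varies.
The classical assembly map
\[
\alpha\colon B\Gamma_+\wedge\IK(\IZ)\to\IK(\IZ[\Gamma])
\]
is the $\IK(\IZ)$--linear extension of $\iota=\iota_1$.

We write $\partial\colon\pi_k(Y;\IZ/p)\to\pi_{k-1}(Y)$ for the Bockstein. Its
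kernel consists of the reductions of integral classes. As $p\geq5$, the Moore
spectrum $\IS/p$ is a homotopy associative and commutative ring spectrum. Let
$v\in\pi_{2p-2}(\IS/p)$ be the Adams element. Its image in $\pi_*(KU;\IZ/p)$
is a unit. The $K(1)$--equivalences are the maps that induce isomorphisms on
$v^{-1}\pi_*(-;\IZ/p)$, see \cite{Mil81} and \cite[Section 4]{Bou79}.

\begin{proposition}\label{classes}
There are classes $y_i\in K_{2i+1}(\IZ[\Gamma];\IZ/p)$, $i\geq1$, which map to
zero in $K_{2i+1}(\IZ;\IZ/p)$ under the augmentation and have the following
properties.
\begin{enumerate}[\rm(1)]
\item $\partial y_i=0$.
\item For all sufficiently large $i$, the class $y_i$ lies in the image of
      $\alpha$ on mod $p$ homotopy groups.
\item $y_i$ is not the reduction of a $p$--power torsion element of
      $K_{2i+1}(\IZ[\Gamma])$.
\end{enumerate}
\end{proposition}

The classes will be products of a unit with powers of a Bott element. We begin
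with the unit. Let $\tr\colon\IK(\IZ[\Gamma_m])\to\IK(\IZ[\Gamma])$ be the
transfer.

\begin{lemma}\label{units}
The quotients $u_m=(1+h_m)/(1+h_m^2)$ are units of $\IZ[\Gamma_m]$. Put
$u=u_1$. Then $\tr(u_m)=u$ in $K_1(\IZ[\Gamma])$ for all $m$.
\end{lemma}

\begin{proof}
Let $h$ be any generator of $\Gamma_m$. Its order $N$ is odd, so
\[
(1+h)(1-h+h^2-\dots+h^{N-1})=2 .
\]
Hence $1+h$ is not a zero divisor, and it generates the ideal $(2,1-h)$. This
ideal is the kernel of the augmentation $\IZ[\Gamma_m]\to\IF_2$ and does not
depend on $h$. Thus $u_m$ is a unit.

For any generator $h$ of $\Gamma_{m+1}$, the elements $1,h,\dots,h^{p-1}$ form
a basis of $\IZ[\Gamma_{m+1}]$ over $\IZ[\Gamma_m]$. Multiplication by $1+h$
has determinant $1+h^p$. So multiplication by $u_{m+1}$ has determinant $u_m$.
The determinant is injective on $K_1$ of the integral group ring of a finite
cyclic group \cite[Theorem 14.2]{Oli88}. Therefore $u_{m+1}$ transfers to
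$u_m$.
\end{proof}

\begin{lemma}\label{prime}
For every $e\geq2$ there are a prime $\ell\equiv1\bmod p^e$ and a ring
homomorphism $\rho\colon\IZ[\Gamma]\to\IF_\ell$ such that $\rho(g)\neq1$ and
$\rho(u)$ is not a $p$--th power.
\end{lemma}

\begin{proof}
Let $\zeta\in\IC$ be a primitive $p$--th root of unity, and define
$\chi\colon\IZ[\Gamma]\to\IZ[\zeta]$ by $\chi(g)=\zeta$. Let $\xi$ be the
$p$--th root of unity with $\xi^2=\zeta$, and put $x=\xi+\xi^{-1}$. Then
$\chi(u)=\xi^{-1}\eta$, where $\eta=x/(x^2-2)$ is a real unit. We have
\[
\eta-1=-\frac{(x-2)(x+1)}{x^2-2},\qquad x-2=\xi^{-1}(\xi-1)^2 .
\]
Modulo the prime $\lambda=1-\zeta$ we have $x+1\equiv3$ and $x^2-2\equiv2$.
Since $p\geq5$, the element $\eta-1$ has $\lambda$--adic valuation exactly
$2$. If $\eta=\gamma^p$ with $\gamma\in\IQ(\zeta)$, then $\gamma$ is integral
and $\gamma\equiv1\bmod\lambda$. This gives $\eta\equiv1\bmod\lambda^p$, a
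contradiction.

Let $F\subset\IC$ be the field generated by the $p^e$--th roots of unity, and
suppose that $\eta$ is a $p$--th power in $F$. Then its real $p$--th root
$\gamma$ lies in $F$. As $F$ is abelian over $\IQ$, all conjugates of $\gamma$
are real. Its conjugates over $\IQ(\zeta)$ are $p$--th roots of $\eta$, so
they equal $\gamma$. Hence $\gamma\in\IQ(\zeta)$, which we have excluded.

Since $\xi$ is a $p$--th power in $F$, it follows that $\chi(u)$ is not. By
Chebotarev's theorem some prime of $F$ of residue degree one, lying over a
prime $\ell\neq p$, does not split in $F(\chi(u)^{1/p})$. Then
$\ell\equiv1\bmod p^e$, and we take for $\rho$ the reduction of $\chi$ modulo
this prime.
\end{proof}

We have $\pi_2(P_1)=\IZ/2$ and $\pi_1(P_1)=\IZ/2\oplus\Gamma$. So $\partial$
identifies $\pi_2(P_1;\IZ/p)$ with $\Gamma$. Let $b$ be the class with
$\partial b=g$. An automorphism $a\in\operatorname{Aut}(\Gamma)=\IF_p^\times$
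sends $b$ to $ab$, and $b$ maps to zero in $\pi_2(\IS;\IZ/p)=0$. We also write
$b$ for $\iota(b)$, and define
\[
y_i=u\,b^i\in K_{2i+1}(\IZ[\Gamma];\IZ/p).
\]
For $i\geq1$ these classes are killed by the augmentation.

\begin{lemma}\label{soule}
We have $\partial y_i=0$ for all $i\geq1$. Moreover, there are $i_0$ and
$c\in\IF_p^\times$ such that $v\,y_i=c\,y_{i+p-1}$ for all $i\geq i_0$.
\end{lemma}

\begin{proof}
Let $P_\infty=\colim_mP_m$. The ring map $P_\infty\to\Sigma^\infty_+BS^1$ is
an isomorphism on mod $p$ homology, and hence an equivalence mod $p^k$ for
every $k$. It sends $b$ to a unit multiple of the reduction of the Bott class
in $\pi_2(\Sigma^\infty_+BS^1)$, because $B\Gamma\to BS^1$ is an isomorphism
on $H_2(-;\IZ/p)$. We draw two conclusions.

First, the image of $b^i$ in $\pi_{2i}(P_\infty;\IZ/p)$ lifts to coefficients
$\IZ/p^{k+1}$ for every $k$. So the image of $\partial(b^i)$ in
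$\pi_{2i-1}(P_\infty)$ is divisible by $p^k$.

Second, inverting the Bott class in $\Sigma^\infty_+BS^1$ yields $KU$, by
Snaith's theorem \cite{Sna81}. Thus
$\pi_*(P_\infty;\IZ/p)[b^{-1}]=\IF_p[b^{\pm1}]$, and $v$ is a unit in this
ring. It follows that $v\,b^{i_0}=c\,b^{i_0+p-1}$ in $\pi_*(P_\infty;\IZ/p)$
for some $i_0\geq1$ and $c\in\IF_p^\times$.

Each of these relations holds already in $P_m$ for some finite $m$. Let $z$ be
an integral or mod $p$ homotopy class of $P_1$, with image $z_m$ in $P_m$. The
transfer is a map of $\IK(\IZ[\Gamma])$--modules, so \ref{units} gives
\[
\tr\big(u_m\,\iota_m(z_m)\big)=u\,\iota(z).
\]
Taking $z=v\,b^{i_0}-c\,b^{i_0+p-1}$ and multiplying by powers of $b$, we
obtain the second claim. Taking $z=\partial(b^i)$, we see that
$\partial y_i=\pm u\,\iota(\partial(b^i))$ is divisible by every power of $p$.
It is also annihilated by $p$. The group $K_{2i}(\IZ[\Gamma])$ is finitely
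generated \cite{Kuk86}, so $\partial y_i=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{classes}]
Property (1) is part of \ref{soule}.

(2) For a commutative ring $A$ put $V(A)=v^{-1}K_*(A;\IZ/p)$. By result (c) of
Section~\ref{sec:coefficient} we have $V(\IZ)\cong V(\IZ[1/p])$, and the
augmentation and $\chi$ induce an isomorphism of rings
\[
V(\IZ[\Gamma])\cong V(\IZ[1/p])\times V(\IZ[1/p,\zeta]).
\]
The first component of $b$ is zero. On the second factor
$\Delta=\operatorname{Aut}(\Gamma)$ acts as the Galois group of
$\IZ[1/p]\to\IZ[1/p,\zeta]$. The order of $\Delta$ is prime to $p$, so by the
transfer every $\Delta$--invariant element of this factor comes from $V(\IZ)$.

Write the class of $u$ in $V(\IZ[\Gamma])$ as $\sum_{k=1}^{p-1}e_k$, where
$a\in\Delta=\IF_p^\times$ acts on $e_k$ as multiplication by $a^{-k}$. Then
$e_kb^k$ is invariant. Choose $w_k\in V(\IZ)$ with the same image as $e_kb^k$
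in the second factor. Fix $i\geq\max(p,i_0)$. Then
\[
y_i=\sum_{k=1}^{p-1}w_k\,b^{i-k}\quad\text{in }V(\IZ[\Gamma]),
\]
since the two sides agree in the second factor and vanish in the first. For
large $N$ it follows that
\[
v^Ny_i=\sum_{k=1}^{p-1}w'_k\,b^{i-k}\quad\text{in }K_*(\IZ[\Gamma];\IZ/p)
\]
with classes $w'_k\in K_*(\IZ;\IZ/p)$. The right hand side lies in the image
of $\alpha$. By \ref{soule}, so does $y_{i+N(p-1)}$. The image of $\alpha$ is
closed under multiplication by $b$, so it contains all later classes as well.

(3) Suppose that $y_i$ is the reduction of $z$, where $p^ez=0$ and $e\geq1$.
Choose $\ell\equiv1\bmod p^{e+1}$ and $\rho$ as in \ref{prime}. The group
$K_{2i+1}(\IF_\ell)$ is cyclic of order $\ell^{i+1}-1$ \cite{Qui72}, and this
order is divisible by $p^{e+1}$. So $\rho_*(z)$ is divisible by $p$, and
$\rho_*(y_i)=0$.

On the other hand, $K_*(\IF_\ell;\IZ/p)$ is the tensor product of an exterior
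algebra on a class of degree $1$ and a polynomial algebra on a class of degree
$2$ \cite{Bro78}. The class $\rho_*(u)$ is nonzero because $\rho(u)$ is not a
$p$--th power. The class $\rho_*(b)$ is nonzero because its Bockstein is
$\rho(g)\neq1$. Hence $\rho_*(y_i)=\rho_*(u)\rho_*(b)^i\neq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Write $B\Gamma_+\wedge\IK(\IZ)=\IK(\IZ)\vee Y$ with
$Y=B\Gamma\wedge\IK(\IZ)$. The homotopy groups of $Y$ are $p$--power torsion,
by the Atiyah--Hirzebruch spectral sequence. For large $i$, property
\ref{classes} (2) gives a mod $p$ class $\tilde x$ with $\alpha(\tilde x)=y_i$.
The composite of $\alpha$ with the augmentation is the projection onto
$\IK(\IZ)$, and the augmentation kills $y_i$. Hence
$\tilde x\in\pi_{2i+1}(Y;\IZ/p)$.

Put $x=\partial\tilde x\in\pi_{2i}(Y)$. Then $px=0$, and
$\alpha(x)=\partial y_i=0$ by \ref{classes} (1). If $x$ were zero, $\tilde x$
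would be the reduction of an element of $\pi_{2i+1}(Y)$. Then $y_i$ would be
the reduction of a $p$--power torsion element, contrary to \ref{classes} (3).
So $x$ is an element of order $p$ in the kernel of $\alpha$.
\end{proof}

\begin{remark}
This is consistent with Theorem~\ref{main}. The class $\tilde x$ is not killed
by $\alpha$. Only its Bockstein $x$ is, and by Theorem~\ref{main} the element
$x$ must then already vanish in the $K(1)$--localization of the domain.
\end{remark}

\begin{thebibliography}{LMMT24}

\bibitem[Bar03]{Bar03}
A.~C. Bartels. On the domain of the assembly map in algebraic $K$--theory.
{\em Algebr. Geom. Topol.}, 3:1037--1050, 2003.

\bibitem[BCKW]{BCKW}
U.~Bunke, D.-C. Cisinski, D.~Kasprowski, and C.~Winges. Controlled objects in
left-exact $\infty$--categories and the Novikov conjecture. arXiv:1911.02338.

\bibitem[BCM20]{BCM20}
B.~Bhatt, D.~Clausen, and A.~Mathew. Remarks on $K(1)$--local $K$--theory.
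{\em Selecta Math. (N.S.)}, 26, Paper No. 39, 2020.

\bibitem[BGT13]{BGT13}
A.~J. Blumberg, D.~Gepner, and G.~Tabuada. A universal characterization of
higher algebraic $K$--theory. {\em Geom. Topol.}, 17:733--838, 2013.

\bibitem[BHM93]{BHM93}
M.~B\"okstedt, W.~C. Hsiang, and I.~Madsen. The cyclotomic trace and algebraic
$K$--theory of spaces. {\em Invent. Math.}, 111:465--539, 1993.

\bibitem[Bou79]{Bou79}
A.~K. Bousfield. The localization of spectra with respect to homology.
{\em Topology}, 18:257--281, 1979.

\bibitem[Bro78]{Bro78}
W.~Browder. Algebraic $K$--theory with coefficients $\IZ/p$. In {\em Geometric
applications of homotopy theory I}, Lecture Notes in Math. 657, pages 40--84.
Springer, 1978.

\bibitem[CMM21]{CMM21}
D.~Clausen, A.~Mathew, and M.~Morrow. $K$--theory and topological cyclic
homology of henselian pairs. {\em J. Amer. Math. Soc.}, 34:411--473, 2021.

\bibitem[CP95]{CP95}
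G.~Carlsson and E.~K. Pedersen. Controlled algebra and the Novikov conjectures
for $K$-- and $L$--theory. {\em Topology}, 34:731--758, 1995.

\bibitem[DL98]{DL98}
J.~F. Davis and W.~L\"uck. Spaces over a category and assembly maps in
isomorphism conjectures in $K$-- and $L$--theory. {\em $K$--Theory},
15:201--252, 1998.

\bibitem[FJ93]{FJ93}
F.~T. Farrell and L.~E. Jones. Isomorphism conjectures in algebraic
$K$--theory. {\em J. Amer. Math. Soc.}, 6:249--297, 1993.

\bibitem[GS96]{GS96}
J.~P.~C. Greenlees and H.~Sadofsky. The Tate spectrum of $v_n$--periodic
complex oriented theories. {\em Math. Z.}, 222:391--405, 1996.

\bibitem[HM97]{HM97}
L.~Hesselholt and I.~Madsen. On the $K$--theory of finite algebras over Witt
vectors of perfect fields. {\em Topology}, 36:29--101, 1997.

\bibitem[HP04]{HP04}
I.~Hambleton and E.~K. Pedersen. Identifying assembly maps in $K$-- and
$L$--theory. {\em Math. Ann.}, 328:27--57, 2004.

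\bibitem[HS96]{HS96}
M.~Hovey and H.~Sadofsky. Tate cohomology lowers chromatic Bousfield classes.
{\em Proc. Amer. Math. Soc.}, 124:3579--3585, 1996.

\bibitem[Kuh04]{Kuh04}
N.~J. Kuhn. Tate cohomology and periodic localization of polynomial functors.
{\em Invent. Math.}, 157:345--370, 2004.

\bibitem[Kuk86]{Kuk86}
A.~O. Kuku. $K_n$, $SK_n$ of integral group-rings and orders.
{\em Contemp. Math.}, 55:333--338, 1986.

\bibitem[LMMT24]{LMMT24}
M.~Land, A.~Mathew, L.~Meier, and G.~Tamme. Purity in chromatically localized
algebraic $K$--theory. {\em J. Amer. Math. Soc.}, 37:1011--1040, 2024.

\bibitem[Lod76]{Lod76}
J.-L. Loday. $K$--th\'eorie alg\'ebrique et repr\'esentations de groupes.
{\em Ann. Sci. \'Ecole Norm. Sup. (4)}, 9:309--377, 1976.

\bibitem[LRRV17]{LRRV17}
W.~L\"uck, H.~Reich, J.~Rognes, and M.~Varisco. Algebraic $K$--theory of group
rings and the cyclotomic trace map. {\em Adv. Math.}, 304:930--1020, 2017.

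\bibitem[L\"uc02]{Lue02}
W.~L\"uck. Chern characters for proper equivariant homology theories and
applications to $K$-- and $L$--theory. {\em J. Reine Angew. Math.},
543:193--234, 2002.

\bibitem[Mal17]{Mal17}
C.~Malkiewich. Coassembly and the $K$--theory of finite groups.
{\em Adv. Math.}, 307:100--146, 2017.

\bibitem[Mil81]{Mil81}
H.~R. Miller. On relations between Adams spectral sequences, with an
application to the stable homotopy of a Moore space.
{\em J. Pure Appl. Algebra}, 20:287--312, 1981.

\bibitem[NS18]{NS18}
T.~Nikolaus and P.~Scholze. On topological cyclic homology. {\em Acta Math.},
221:203--409, 2018.

\bibitem[Oli88]{Oli88}
R.~Oliver. {\em Whitehead groups of finite groups}. London Math. Soc. Lecture
Note Ser. 132. Cambridge University Press, 1988.

\bibitem[Qui72]{Qui72}
D.~Quillen. On the cohomology and $K$--theory of the general linear groups
over a finite field. {\em Ann. of Math. (2)}, 96:552--586, 1972.

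\bibitem[Sna81]{Sna81}
V.~Snaith. Localized stable homotopy of some classifying spaces.
{\em Math. Proc. Cambridge Philos. Soc.}, 89:325--330, 1981.

\bibitem[Sou81]{Sou81}
C.~Soul\'e. On higher $p$--adic regulators. In {\em Algebraic $K$--theory,
Evanston 1980}, Lecture Notes in Math. 854, pages 372--401. Springer, 1981.

\bibitem[UW17]{UW17}
M.~Ullmann and X.~Wu. Note on the injectivity of the Loday assembly map.
{\em J. Algebra}, 489:460--462, 2017.

\end{thebibliography}

\end{document}
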